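\documentclass[a4paper,10pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb}

\newtheorem{Def}{Definition}[section]
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Assumption}[Def]{Assumption}
\newtheorem{Rem}[Def]{Remark}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Example}[Def]{Example}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mcf}{\mathcal{F}}
\newcommand{\mco}{\mathcal{O}}
\newcommand{\mcx}{\mathcal{X}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\ve}{\varepsilon}

\title[Uniqueness in law for nondegenerate stochastic heat equations]
{Uniqueness in law for stochastic heat and Volterra equations with nondegenerate H\"older coefficients}
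\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Stochastic heat equation, stochastic Volterra equation, uniqueness in law, H\"older coefficient, extended Poisson equation.}

\begin{document}

\begin{abstract}
We study the stochastic heat equation on a bounded interval, driven by space-time white noise, with a noise coefficient that is H\"older continuous and does not vanish.
We prove uniqueness in law for every positive H\"older exponent.
The general theorems known to us need an exponent above $3/4$, and below that value uniqueness can fail when the coefficient has a zero.
The result holds for systems with measurable drift, and also covers stochastic wave equations and stochastic Volterra equations with arbitrarily rough fractional kernels.
The proof regards the equation with frozen coefficient as a misspecified Gaussian model, and removes the misspecification by solving an extended Poisson equation.
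The solution is an explicit series, whose convergence rests on a determinant estimate that uses no regularity of the kernel.
\end{abstract}

\maketitle

\section{Introduction}

Stochastic partial differential equations with non-Lipschitz coefficients arise as scaling limits of particle systems, and their Volterra counterparts arise in models of rough volatility.
To identify such a limit, or to speak of \emph{the} model, one needs uniqueness in law.
For finite-dimensional diffusions the theorem of Stroock and Varadhan \cite{SV} provides it as soon as the diffusion matrix is continuous and nondegenerate.
Much less is known for the stochastic heat equation
\begin{equation}\label{SHE}
\partial_t u=\tfrac12\partial_x^2u+b(u)+\sigma(u)\dot W
\end{equation}
with space-time white noise $\dot W$.
Mytnik and Perkins \cite{MP} proved pathwise uniqueness when $\sigma$ is H\"older continuous with exponent above $3/4$.
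Mueller, Mytnik and Perkins \cite{MMP} showed that even uniqueness in law fails for $\sigma(u)=|u|^\alpha$ with $\alpha<3/4$.
Particular coefficients have been treated by duality, for instance in \cite{My} and \cite{AT}.

The counterexample of \cite{MMP} starts from a zero of $\sigma$.
This leaves the question whether nondegeneracy restores uniqueness in law, as it does in finite dimensions.
Infinite-dimensional versions of the perturbation method were developed in \cite{Za}, \cite{ABGP} and \cite{BP}.
Bass and Perkins \cite{BP} take up this question for the heat equation, but they need a nonlocal, smoothing coefficient, and the pointwise coefficient in \eqref{SHE} is not covered.
Han \cite{Han} treated nondegenerate coefficients by the generalized coupling method (cf.\ \cite{KS}), again for exponents above $3/4$.
For Volterra equations, the uniqueness theorems of Mytnik and Salisbury \cite{MS} and of Hamaguchi \cite{Ham} require more regularity of $\sigma$ as the kernel becomes more singular.

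In this paper we answer the question on a bounded interval: any H\"older exponent suffices.
We work with the general equation
\begin{equation}\label{eq}
u(z)=u_0(z)+\int_D G(z,z')\big\{b(z',u(z'))\,dz'+\sigma(z',u(z'))\,W(dz')\big\},\qquad z\in D,
\end{equation}
where:
\begin{itemize}
\item $D=[0,T]\times\mco$ and $\mco=[0,1]^q$, with Lebesgue measure. For $q=0$, $\mco$ is a point of unit mass;
\item $W$ is an $\R^r$-valued white noise on $D$, and $u$ takes values in $\R^d$;
\item $u_0$ is a deterministic continuous function, and $G$ is a deterministic $d\times r$ matrix kernel;
\item $b$ takes values in $\R^r$, and $\sigma$ in the $r\times r$ matrices.
\end{itemize}
Table \ref{comp} compares our result with the earlier ones.

\begin{table}[t]
\centering
\caption{Uniqueness for equations with an $\alpha$-H\"older noise coefficient}\label{comp}
\begin{tabular}{ccccc}
\hline
Equation & Coefficient & Exponent & Conclusion & Ref.\\ \hline
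heat, line & may vanish & $\alpha>3/4$ & pathwise uniqueness & \cite{MP}\\
heat, line & $|u|^\alpha$ & $\alpha<3/4$ & nonuniqueness in law & \cite{MMP}\\
heat, interval & nondegenerate & $\alpha>3/4$ & uniqueness in law & \cite{Han}\\
Volterra, $t^{H-1/2}$, $H<1/2$ & scalar, may vanish & $\alpha>1/(1+2H)$ & pathwise uniqueness & \cite{MS}\\
heat on an interval; Volterra & nondegenerate & $\alpha>0$ & uniqueness in law & this paper\\ \hline
\end{tabular}
\end{table}

Our argument has a parallel in statistics.
Uehara \cite{Ue} studied Gaussian quasi-likelihood estimation of a L\'evy driven equation whose coefficients are modelled incorrectly.
There the score is a martingale plus a time integral that records the gap between the true and the modelled coefficients.
That integral is converted into a martingale by solving a Poisson equation in the extended sense of Veretennikov and Kulik \cite{VK}, so that the solution need not be smooth.
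A similar structure appears here, with the frozen-coefficient version of \eqref{eq} as the incorrect Gaussian model.
Its characteristic functional is a martingale up to a misspecification term.
We solve the corresponding extended Poisson equation by one formula, valid for all solutions of the localized equation, and this determines their law.

The formula is a perturbation series of parametrix type written in Fourier variables.
It is related to the series in \cite{SV} and to the duality methods of \cite{My} and \cite{AT}.
The new step is the proof of its convergence, Lemma \ref{key}.
That proof borrows the log-determinant potential from stochastic regression \cite{LW}, and the idea of choosing rank-one updates so as to stay behind a barrier from Batson, Spielman and Srivastava \cite{BSS}.

Section \ref{AS} contains the assumptions and the freezing scheme.
Section \ref{Main} states:
\begin{enumerate}
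\item uniqueness in law for \eqref{eq} (Theorem \ref{UL});
\item the solvability and stability of the extended Poisson equation (Proposition \ref{EPE});
\item a perturbative result on the whole line (Corollary \ref{line}).
\end{enumerate}
Examples follow in Section \ref{Ex}, and the proofs are collected in Section \ref{AP}.

\section{Assumptions and freezing scheme}\label{AS}

We use the following notation.
\begin{itemize}
\item Points of $D$ are written $z=(t,x)$, $z'=(t',x')$, $z_j=(t_j,x_j)$. The symbol $\int_{t_1}^{t_2}\!\int$ denotes integration over $(t_1,t_2]\times\mco$.
\item $|\cdot|$ is the Euclidean or Frobenius norm, $\|\cdot\|$ the norm of $L^2(D)$, and $\|\cdot\|_\infty$ the supremum norm.
\item $\|f\|_\beta=\|f\|_\infty+\sup_{y\ne y'}|f(y)-f(y')|/|y-y'|^\beta$ for $\beta\in(0,1]$.
\item $a=\sigma\sigma^\top$, $\ \mcx=C(D;\R^d)$, and $\chi(y)=(2-|y|)^+\wedge1$.
\item Stochastic integrals are those of Walsh \cite{Wa}. When they depend on a parameter, we take jointly measurable versions, and continuous ones when these exist.
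\end{itemize}

A \emph{solution} of \eqref{eq} consists of a filtered probability space satisfying the usual conditions, an $(\mcf_t)$-white noise $W$, and a continuous adapted field $u$ for which \eqref{eq} holds almost surely for each $z$.

\begin{Assumption}\label{Ker}
$G$ is Borel, $G(z,z')=0$ for $t'\ge t$, and for some $\gamma,C>0$,
\[
\|G(z_1,\cdot)-G(z_2,\cdot)\|\le C|z_1-z_2|^{\gamma},\qquad z_1,z_2\in D.
\]
\end{Assumption}

Comparing $z=(t,x)$ with $(0,x)$ and with $(t-\eta,x)$, we see that this assumption implies
\begin{equation}\label{short}
\sup_z\|G(z,\cdot)\|<\infty,\qquad \int_{t-\eta}^t\!\int|G(z,z')|^2dz'\le C^2\eta^{2\gamma}\quad(0<\eta\le t).
\end{equation}
No lower bound on $G$ is imposed.

\begin{Assumption}\label{Coef}
$b$ and $\sigma$ are Borel. For every $L>0$ there are $K,\kappa>0$ and $\alpha\in(0,1]$ such that, for all $z\in D$ and $|y|,|y'|\le L$,
\[
|b(z,y)|+|\sigma(z,y)|\le K,\qquad a(z,y)\ge\kappa I,\qquad |a(z,y)-a(z,y')|\le K|y-y'|^\alpha .
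\]
\end{Assumption}

We now describe the freezing.
Fix $L$, and put $a^L(z,y)=a(z,\pi y)$, where $\pi$ is the projection onto the closed ball of radius $L$.
Given $X\in\mcx$, to be thought of as a forecast of $u$, and $\rho\in(0,1]$, we split the covariance into two parts.
\begin{enumerate}
\item \emph{Gaussian working model.} Set
\begin{equation}\label{a0}
a_0(z)=a^L(z,X(z)).
\end{equation}
\item \emph{Misspecification.} Set
\begin{equation}\label{fdef}
f(z,y)=\chi(y/\rho)\big\{a^L(z,X(z)+y)-a_0(z)\big\}.
\end{equation}
\end{enumerate}
Then $a_0+f$ is a convex combination of values of $a^L$.
It equals $a(z,X(z)+y)$ when $|y|\le\rho$ and $|X(z)+y|\le L$.
Moreover $|f|\le2K\rho^\alpha$ and $|f(z,y)-f(z,y')|\le4K(|y-y'|\wedge\rho)^\alpha$, so that
\begin{equation}\label{fsmall}
\|f(z,\cdot)\|_{\alpha/2}\le6K\rho^{\alpha/2}.
\end{equation}

The next assumption keeps only what the Poisson equation needs.
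In it, $\mco$ may also be $\R^q$.

\begin{Assumption}\label{Froz}
Let $\beta\in(0,1]$ and $V,\ve>0$.
\begin{enumerate}
\item $G$ is Borel, $G(z,z')=0$ for $t'\ge t$, and $\sup_z\|G(z,\cdot)\|^2\le V$.
\item $X$ is an $\mcf_0$-measurable random element, and $a_0(z)=a_0(X,z)$ and $f(z,y)=f(X,z,y)$ are bounded measurable functions with values in the symmetric $r\times r$ matrices.
We have $a_0\ge I$ and $\|f(z,\cdot)\|_\beta\le\ve$, and $f(z,\cdot)$ vanishes outside a ball that does not depend on $(X,z)$.
\item $M(dz)=\Sigma(z)W(dz)$ for a bounded predictable $r\times r$ field $\Sigma$, and $v$ is a predictable version of $v(z)=\int G(z,z')M(dz')$.
\end{enumerate}
\end{Assumption}

Under this assumption we define the \emph{residual}
\[
\Delta(z)=\Sigma(z)\Sigma(z)^\top-a_0(z)-f(z,v(z)).
\]
It vanishes when $v$ solves the equation with covariance $a_0+f$.
Allowing $\Delta\ne0$ lets us apply the result to approximate solutions.

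\section{Main results}\label{Main}

\begin{Thm}\label{UL}
Under Assumptions \ref{Ker} and \ref{Coef}, any two solutions of \eqref{eq} have the same law on $\mcx$.
\end{Thm}

Weak existence for bounded continuous coefficients is standard (see, for example, \cite{Sh} and \cite{ACLP}), and we do not discuss it.

Let us explain where the Poisson equation enters.
Suppose that Assumption \ref{Froz} holds.
For a Borel function $h\in L^2(D;\R^r)$, put
\[
M_t(h)=\int_0^t\!\int h(z')\cdot M(dz'),\qquad
Z_t(h)=\exp\Big\{\ii M_t(h)-\frac12\int_t^T\!\int h^\top a_0h\,dz'\Big\}.
\]
If the working model were correct, $Z(h)$ would be a martingale with terminal value $e^{\ii M_T(h)}$.
In general, It\^o's formula shows that
\begin{equation}\label{ito}
Z_t(h)+\frac12\int_0^t\!\int Z_{t'}(h)\,h(z')^\top\big\{f(z',v(z'))+\Delta(z')\big\}h(z')\,dz'
\end{equation}
is a martingale.
The integral is the counterpart of the misspecification term in \cite{Ue}.
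To remove it, we use the following time-dependent form of the notion introduced in \cite{VK}.

\begin{Def}
For adapted processes $F$ and $g$, we write $\tilde{\mathcal A}F=g$ if $F_t-\int_0^tg_{t'}dt'$ is a martingale.
\end{Def}

When $\Delta=0$, the extended Poisson equation to be solved is
\begin{equation}\label{epe}
(\tilde{\mathcal A}F)_t=\frac12Z_t(h)\int_\mco h(z)^\top f(z,v(z))h(z)\,dx,\qquad F_T=0.
\end{equation}
For any single law, a conditional expectation solves \eqref{epe}.
What we need is a solution whose initial value does not depend on the law.

\begin{Prop}\label{EPE}
There are $\ve_0,C_0>0$, depending only on $\beta,d,r,V$, with the following property.
Let Assumption \ref{Froz} hold with $\ve\le\ve_0$, and let $h\in L^2(D;\R^r)$.
Then the series \eqref{series} below defines a bounded adapted process $U(h)$ such that
\begin{equation}\label{stab}
\E\Big|\E\big[e^{\ii M_T(h)}\,\big|\,\mcf_t\big]-U_t(h)\Big|\le C_0(1+\|h\|^2)\sup_{z}\E|\Delta(z)|,\qquad t\in[0,T].
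\end{equation}
Furthermore $U_0(h)=\Psi_h(X)$, where the bounded measurable function $\Psi_h$ is determined by $G$, $a_0$, $f$ and $h$.
In particular, if $\Delta=0$, then $F=U(h)-Z(h)$ solves \eqref{epe}.
\end{Prop}

\begin{Rem}
Taking absolute values under the Fourier integrals bounds the $n$-th term of the series by a power of the $L^1$-norm of the Fourier transform of $f$.
For $d=1$, H\"older continuity controls this norm only for exponents above $1/2$.
Lemmas \ref{key} and \ref{smooth} replace it by the supremum norms of the dyadic pieces of $f$, with a loss of an arbitrarily small power of the frequency.
\end{Rem}

Proposition \ref{EPE} does not need a compact domain, which gives the following.

\begin{Cor}\label{line}
Let $T>0$ and $\beta\in(0,1]$.
There is $\ve_1>0$ such that, if $\|\sigma^2-1\|_\beta\le\ve_1$, then all mild solutions of \eqref{SHE} on $[0,T]\times\R$ with $b=0$ and a given bounded Borel initial function have the same finite-dimensional distributions.
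\end{Cor}

\begin{Rem}
On the whole line we have not removed the smallness condition.
The proof of Theorem \ref{UL} stops the solution when it leaves a uniform neighbourhood of its forecast, and on the line this happens immediately.
We also make no claim about pathwise uniqueness, merely continuous coefficients, or spatially correlated noise.
\end{Rem}

\section{Examples}\label{Ex}

\begin{Example}[Heat equation]
Consider \eqref{SHE} on $[0,1]$ with periodic, Dirichlet or Neumann boundary conditions, and a continuous initial function compatible with them.
The mild formulation is \eqref{eq} with $G(z,z')=p_{t-t'}(x,x')1_{\{t'<t\}}$, where $p$ is the heat kernel.
The standard estimate
\[
\|G(z_1,\cdot)-G(z_2,\cdot)\|^2\le C\big(|t_1-t_2|^{1/2}+|x_1-x_2|\big)
\]
(cf.\ \cite{Wa}) gives Assumption \ref{Ker}.
Hence uniqueness in law holds whenever $b$ is Borel and locally bounded, and $\sigma$ is locally H\"older continuous and has no zero.
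This applies to $\sigma(u)=\delta+|u|^\alpha$ for all $\delta>0$ and $\alpha\in(0,1)$.
A diagonal kernel $G$ gives the same conclusion for systems, possibly with different diffusivities.
\end{Example}

\begin{Example}[Volterra equation]
Let $q=0$, and consider in $\R^d$
\[
u_t=u_0+\int_0^t(t-t')^{H-1/2}\big\{b(u_{t'})\,dt'+\sigma(u_{t'})\,dW_{t'}\big\},\qquad H\in(0,1).
\]
Assumption \ref{Ker} holds with $\gamma=H$.
Uniqueness in law follows if $b$ is Borel and locally bounded, and $\sigma\sigma^\top$ is locally H\"older continuous and positive definite.
No relation between $H$ and the H\"older exponent is required.
\end{Example}

\begin{Example}[Wave equation]
For $\partial_t^2u=\partial_x^2u+b(u)+\sigma(u)\dot W$ on the circle, the kernel is a finite sum of multiples of indicators of backward light cones.
Assumption \ref{Ker} holds with $\gamma=1/2$.
Thus Theorem \ref{UL} applies to continuous initial data, under the same conditions on $b$ and $\sigma$ as for the heat equation.
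\end{Example}

\section{Appendix}\label{AP}

Throughout, we put $t_0=T$ and
\[
D_n(t)=\{\bz=(z_1,\dots,z_n)\in D^n:\ T>t_1>\dots>t_n>t\},\qquad D_n=D_n(0).
\]
We prepare three lemmas for Proposition \ref{EPE}.
The first says that the density of the first $n$ points of a point process, run backward in time, has mass at most one.

\begin{Lem}\label{pp}
For $j=1,\dots,n$, let $\lambda_j(z;z_1,\dots,z_{j-1})\ge0$ be measurable, and integrable in $z$ over $[0,t_{j-1})\times\mco$.
Given $\bz\in D_n$, set $\lambda(z)=\lambda_j(z;z_1,\dots,z_{j-1})$ for $t\in[t_j,t_{j-1})$.
Then
\[
\int_{D_n}\prod_{j=1}^n\lambda(z_j)\,\exp\Big\{-\int_{t_n}^T\!\int\lambda\,dz\Big\}\,d\bz\le1 .
\]
\end{Lem}

\begin{proof}
Fix $z_1,\dots,z_{n-1}$, and let $\bar\lambda(t)=\int_\mco\lambda_n\,dx$.
The integral in $z_n$ of the factors that depend on it is
\[
\int_0^{t_{n-1}}\bar\lambda(t)\exp\Big\{-\int_t^{t_{n-1}}\bar\lambda\Big\}dt\le1 .
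\]
Repeat this with $z_{n-1},\dots,z_1$.
\end{proof}

In the next two lemmas Assumption \ref{Froz} is in force, and we fix $h$, $n\ge1$ and $s_1,\dots,s_n>0$.
For $\bz\in D_n$ and $\bxi=(\xi_0,\xi_1,\dots,\xi_n)\in\R\times(\R^d)^n$, we write
\begin{equation}\label{phi}
\phi(z)=\xi_0h(z)+\sum_{j=1}^nG(z_j,z)^\top\xi_j=\ell(z)^\top\bxi .
\end{equation}
Here $\ell(z)$ is the $(1+nd)\times r$ matrix with row blocks $h(z)^\top,G(z_1,z),\dots,G(z_n,z)$.
Since $G$ is causal, for $t\ge t_j$ the value $\phi(z)$ does not involve $(z_i,\xi_i)$ with $i\ge j$.

\begin{Lem}\label{key}
There are deterministic measurable functions $\Lambda_1,\dots,\Lambda_n:D_n\to[0,\infty)$ with the following properties.
\begin{enumerate}
\item $\Lambda_j=0$ only if $\ell(z_j)=0$. With the convention $0/0=0$, we have for all $\bz$ and $\bxi$
\begin{equation}\label{bessel}
\sum_{j=1}^n\frac{|\phi(z_j)|^2}{\Lambda_j}\le\xi_0^2+\sum_{j=1}^ns_j|\xi_j|^2+\int_{t_n}^T\!\int|\phi|^2dz .
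\end{equation}
\item For every $\theta\in(0,1/2]$,
\begin{equation}\label{mass}
\int_{D_n}\prod_{j=1}^n\Lambda_j\,d\bz\le(1+\|h\|^2)\prod_{j=1}^n\frac2\theta\Big(1+\frac V{s_j}\Big)^{2\theta d}.
\end{equation}
\end{enumerate}
\end{Lem}

\begin{proof}
Let $S=\operatorname{diag}(1,s_1I_d,\dots,s_nI_d)$.
Successively for $j=1,\dots,n$, and for $t\in[t_j,t_{j-1})$, define
\begin{gather*}
B(t)=S+\int_t^T\!\int\ell\ell^\top dz'-\sum_{i<j}\frac{\ell(z_i)\ell(z_i)^\top}{\Lambda_i},\\
\lambda(z)=2\tr\big(\ell(z)^\top B(t)^{-1}\ell(z)\big),\qquad\Lambda_j=\lambda(z_j).
\end{gather*}
We check that $B$ stays positive definite as $t$ decreases.
It starts from $S$, and it increases between the times $t_j$.
At $t_j$ it is replaced by
\[
B(t_j)-\frac{\ell(z_j)\ell(z_j)^\top}{\Lambda_j}=B(t_j)^{1/2}(I-N_j)B(t_j)^{1/2}.
\]
If $\ell(z_j)=0$, then $N_j=0$.
Otherwise $N_j$ is nonnegative definite and $\tr N_j=1/2$, by the choice of $\Lambda_j$.
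In both cases $I-N_j$ is positive definite, and
\begin{equation}\label{half}
\det(I-N_j)\ge1-\tr N_j\ge1/2 .
\end{equation}
So the construction is well defined, and the final matrix
\[
B_*=S+\int_{t_n}^T\!\int\ell\ell^\top dz-\sum_{j=1}^n\frac{\ell(z_j)\ell(z_j)^\top}{\Lambda_j}
\]
is positive definite.
This proves \eqref{bessel}.

Between the times $t_j$, the function $\log\det B$ is absolutely continuous, and
\[
-\frac d{dt}\log\det B(t)=\int_\mco\tr\big(B(t)^{-1}\ell(z)\ell(z)^\top\big)dx=\frac12\int_\mco\lambda(z)\,dx .
\]
Together with \eqref{half}, this gives
\[
\exp\Big\{\frac12\int_{t_n}^T\!\int\lambda\,dz\Big\}\le2^n\frac{\det B_*}{\det S}.
\]
The diagonal entries of $B_*$ are at most $1+\|h\|^2$ in the first position, and at most $s_j+V$ in the $j$-th block.
Hadamard's inequality therefore yields
\begin{equation}\label{comp2}
\exp\Big\{\frac12\int_{t_n}^T\!\int\lambda\,dz\Big\}\le2^n(1+\|h\|^2)\prod_{j=1}^n\Big(1+\frac V{s_j}\Big)^d .
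\end{equation}

On $[t_j,t_{j-1})\times\mco$, the function $\lambda$ is given by a formula that involves only $z$ and $z_1,\dots,z_{j-1}$.
This formula defines an integrable function on $[0,t_{j-1})\times\mco$.
Hence Lemma \ref{pp} applies to $\theta\lambda$.
It shows that $\theta^n\int_{D_n}\prod_j\Lambda_j\,d\bz$ is at most the right-hand side of \eqref{comp2} raised to the power $2\theta$.
Since $2\theta\le1$, we obtain \eqref{mass}.
\end{proof}

Inequality \eqref{bessel} lets us give each factor $\phi(z_j)\phi(z_j)^\top$ a Gaussian weight of its own.
The next lemma uses this to return from Fourier variables to supremum norms.

\begin{Lem}\label{smooth}
Let $\mu_1,\dots,\mu_n$ be finite measures on $\R^d$ with values in the complex $r\times r$ matrices, and let $g_j(y)=\int e^{\ii\xi\cdot y}\mu_j(d\xi)$.
Let $\bz\in D_n$ and $t\le t_n$, and define $\phi$ by \eqref{phi} with $\xi_0=1$.
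Then, for each sample point,
\[
\Big|\int Z_t(\phi)\prod_{j=1}^ne^{-s_j|\xi_j|^2/2}\,\phi(z_j)^\top\mu_j(d\xi_j)\phi(z_j)\Big|\le\sqrt e\,\prod_{j=1}^n(r+1)\Lambda_j\|g_j\|_\infty .
\]
Here $M_t(\phi)$ is understood as $M_t(h)+\sum_j\xi_j\cdot y_j$, with $y_j=\int_0^t\!\int G(z_j,z')M(dz')$.
\end{Lem}

\begin{proof}
If some $\Lambda_j$ vanishes, so does the integral.
Suppose that all of them are positive.
Since $a_0\ge I$ and $t\le t_n$, inequality \eqref{bessel} shows that the quadratic form
\[
Q(\bxi)=\xi_0^2+\sum_js_j|\xi_j|^2+\int_t^T\!\int\phi^\top a_0\phi\,dz'-\sum_j\frac{|\phi(z_j)|^2}{\Lambda_j}
\]
is nonnegative.
On an auxiliary probability space with expectation $\tilde\E$, take independent vectors $\zeta_0,\dots,\zeta_n$ as follows.
The vector $\zeta_0$ is centred Gaussian with $\tilde\E e^{\ii\bxi\cdot\zeta_0}=e^{-Q(\bxi)/2}$, and $\zeta_1,\dots,\zeta_n$ are standard Gaussian in $\R^r$.
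Differentiating the Gaussian characteristic function twice gives
\[
ww^\top e^{-|w|^2/(2\Lambda_j)}=\Lambda_j\,\tilde\E\Big[(I-\zeta_j\zeta_j^\top)\,e^{\ii w\cdot\zeta_j/\sqrt{\Lambda_j}}\Big],\qquad w\in\R^r .
\]
Apply this with $w=\phi(z_j)=\ell(z_j)^\top\bxi$, and put
\[
(H_0,H_1,\dots,H_n)=\zeta_0+\sum_{j=1}^n\Lambda_j^{-1/2}\ell(z_j)\zeta_j\in\R\times(\R^d)^n .
\]
By Fubini's theorem, the integral in the statement equals
\[
\sqrt e\,e^{\ii M_t(h)}\,\tilde\E\Big[e^{\ii H_0}\prod_{j=1}^n\Lambda_j\tr\big\{g_j(y_j+H_j)(I-\zeta_j\zeta_j^\top)\big\}\Big].
\]
The factor $\sqrt e$ compensates for the term $\xi_0^2=1$ in $Q$.
Bound each trace by $\|g_j\|_\infty|I-\zeta_j\zeta_j^\top|$.
The claim follows from independence and $\tilde\E|I-\zeta_j\zeta_j^\top|^2=r^2+r$.
\end{proof}

\medskip
\noindent\textbf{Proof of Proposition \ref{EPE}.}
\emph{Step 1: dyadic decomposition.}
Let $\Gamma_s$ be the density of $N(0,sI_d)$.
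With convolution in the variable $y$, put
\[
g_0=\Gamma_1*f,\qquad g_k=(\Gamma_{4^{-k}}-\Gamma_{7\cdot4^{-k}})*f\quad(k\ge1),\qquad f_k=\Gamma_{4^{-k}}*g_k .
\]
The sum $f_0+\dots+f_k$ telescopes to $\Gamma_{2\cdot4^{-k}}*f$.
Since $\|\Gamma_s*f-f\|_\infty\le\ve(ds)^{\beta/2}$, we have
\begin{equation}\label{gk}
f=\sum_{k\ge0}f_k,\qquad\|f_k\|_\infty\le\|g_k\|_\infty\le C_1\ve\,2^{-k\beta},\qquad C_1=2\sqrt{7d}.
\end{equation}
The function $f$ is bounded and has bounded support in $y$.
Hence $g_k(z,y)=\int\hat g_k(z,\xi)e^{\ii\xi\cdot y}d\xi$, where $\hat g_k$ is bounded uniformly in $(X,z,\xi)$ and integrable in $\xi$.
Thus
\begin{equation}\label{four}
f_k(z,y)=\int\hat g_k(z,\xi)\,e^{-4^{-k}|\xi|^2/2}\,e^{\ii\xi\cdot y}\,d\xi .
\end{equation}

\emph{Step 2: the expansion.}
Fix $t$, and a complex $\mcf_t$-measurable variable $Y$ with $|Y|\le1$.
For $n\ge0$ and $\bk=(k_1,\dots,k_n)\in\{0,1,\dots\}^n$, take $\phi$ as in \eqref{phi} with $\xi_0=1$.
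Write $d\bxi=d\xi_1\cdots d\xi_n$, and define
\begin{align*}
c_\bk&=\prod_{j=1}^n\Big\{-\frac12\,\phi(z_j)^\top\hat g_{k_j}(z_j,\xi_j)\,\phi(z_j)\,e^{-4^{-k_j}|\xi_j|^2/2}\Big\},\\
U_t^\bk&=\int_{D_n(t)}\int c_\bk\,Z_t(\phi)\,d\bxi\,d\bz,\\
R^\bk&=\int_{D_n(t)}\int\E\big[Yc_\bk\,Z_{t_n}(\phi)\big]\,d\bxi\,d\bz,\\
J^\bk&=-\frac12\int_{D_{n+1}(t)}\int\E\big[Yc_\bk\,\phi(z_{n+1})^\top\Delta(z_{n+1})\phi(z_{n+1})\,Z_{t_{n+1}}(\phi)\big]\,d\bxi\,d\bz .
\end{align*}
For $n=0$ this means $U_t^\emptyset=Z_t(h)$ and $R^\emptyset=\E[Ye^{\ii M_T(h)}]$.

These integrals converge absolutely for each fixed $\bk$.
Indeed, $|Z_{t'}(\phi)|\le\exp\{-\frac12\int_{t'}^T\!\int|\phi|^2\}$.
For fixed $\bxi$, Lemma \ref{pp} with $\lambda=|\phi|^2/2$ bounds the integral in $\bz$.
The Gaussian factors in $c_\bk$ then make the integral in $\bxi$ finite.
The same argument applies to $J^\bk$ with $\Delta$ replaced by any bounded field.

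The variable $Yc_\bk$ is $\mcf_t$-measurable and bounded for fixed $(\bz,\bxi)$.
Apply the martingale property \eqref{ito}, with $\phi$ in place of $h$, between the times $t$ and $t_n$.
Call the new integration variable $z_{n+1}$, and expand $f$ by \eqref{gk} and \eqref{four}.
Since $G(z_{n+1},\cdot)$ vanishes from time $t_{n+1}$ on,
\[
e^{\ii\xi\cdot v(z_{n+1})}Z_{t_{n+1}}(\phi)=Z_{t_{n+1}}\big(\phi+G(z_{n+1},\cdot)^\top\xi\big).
\]
For the same reason, adding this term to $\phi$ does not change $\phi(z_1),\dots,\phi(z_{n+1})$.
We obtain
\begin{equation}\label{rec}
R^\bk=\E[YU_t^\bk]+J^\bk+\sum_{k\ge0}R^{(\bk,k)} .
\end{equation}
The sum over $k$ may be taken outside the integrals because $\sum_k\|f_k\|_\infty<\infty$.

\emph{Step 3: convergence.}
Take $s_j=4^{-k_j}$ and $\theta=\beta/(8d)$ in Lemma \ref{key}.
Then
\[
\int_{D_n}\prod_j\Lambda_j\,d\bz\le(1+\|h\|^2)\prod_jC_2\,2^{k_j\beta/2},\qquad C_2=\frac{16d(1+V)}\beta .
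\]
Choose $\ve_0$ so that
\[
\frac{r+1}2\,C_1C_2\,\ve_0\sum_{k\ge0}2^{-k\beta/2}=\frac12 .
\]
For each $\bz$, bound the integral in $\bxi$ by Lemma \ref{smooth}, and then integrate in $\bz$.
By \eqref{gk}, summing over all $\bk$ of length $n$ gives
\begin{equation}\label{geo}
\sum_\bk|U_t^\bk|\le\sqrt e\,(1+\|h\|^2)\,2^{-n},\qquad\sum_\bk|R^\bk|\le\sqrt e\,(1+\|h\|^2)\,2^{-n}.
\end{equation}

For $J^\bk$ we use the two lemmas with $n+1$ points, taking $s_{n+1}=1$ and $\mu_{n+1}=\Delta(z_{n+1})\delta_0$.
The functions $\Lambda_j$ are deterministic, so the expectation falls only on $|\Delta(z_{n+1})|$.
This gives
\begin{equation}\label{geoJ}
\sum_\bk|J^\bk|\le\sqrt e\,(1+\|h\|^2)\,2^{-n}\,\frac{r+1}2\,C_2\sup_z\E|\Delta(z)| .
\end{equation}

By \eqref{geo}, the series
\begin{equation}\label{series}
U_t(h)=\sum_{n\ge0}\ \sum_{\bk\in\{0,1,\dots\}^n}U_t^\bk
\end{equation}
converges absolutely and is bounded.
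Clearly $U_T(h)=Z_T(h)$.
The noise does not appear in $Z_0(\phi)$, so $U_0(h)$ has the form $\Psi_h(X)$.

Iterate \eqref{rec} starting from $\bk=\emptyset$.
The remainder tends to zero by \eqref{geo}, and hence
\[
\E\big[Y\{e^{\ii M_T(h)}-U_t(h)\}\big]=\sum_{n\ge0}\sum_\bk J^\bk .
\]
Using \eqref{geoJ} and taking the supremum over $Y$, we get \eqref{stab}.
If $\Delta=0$, then $U(h)$ is a martingale by \eqref{stab}.
Subtracting the martingale \eqref{ito} shows that $U(h)-Z(h)$ solves \eqref{epe}. $\square$

\medskip
To prove Theorem \ref{UL}, we first treat a stopped equation without drift.
For a continuous adapted field $u$, let
\[
\tau=\inf\{t:\sup_x|u(t,x)|\ge L\}\wedge T .
\]

\begin{Lem}\label{stop}
Suppose that Assumptions \ref{Ker} and \ref{Coef} hold, and fix $L$.
All continuous adapted fields $u$ satisfying
\begin{equation}\label{stopped}
u(z)=u_0(z)+\int G(z,z')M(dz'),\qquad M(dz)=1_{\{t\le\tau\}}\sigma(z,u(z))W(dz),
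\end{equation}
have the same law when restricted to the set $\{\|u\|_\infty<L\}$.
\end{Lem}

\begin{proof}
Replacing $(G,\sigma)$ by $(\sqrt\kappa\,G,\sigma/\sqrt\kappa)$, we may assume that $a^L\ge I$.
Let $\beta=\alpha/2$ and $V\ge\sup_z\|G(z,\cdot)\|^2$.
Fix $\rho\in(0,1]$ so small that the right-hand side of \eqref{fsmall} is at most $\ve_0$.

For an integer $N$, let $T_m=mT/N$ and $D^{(m)}=[T_m,T_{m+1}]\times\mco$.
For all $z\in D$, put
\[
X_m(z)=u_0(z)+\int_0^{T_m}\!\!\int G(z,z')M(dz'),\qquad v_m(z)=\int_{T_m}^{T_{m+1}}\!\!\int G(z,z')M(dz').
\]
By the Burkholder--Davis--Gundy inequality and Kolmogorov's criterion, these are random elements of $\mcx$.
We have $X_{m+1}=X_m+v_m$ and $X_N=u$, and $u=X_m+v_m$ on $D^{(m)}$.
Define the open set
\[
O_m=\Big\{(\mathsf x,\mathsf v)\in\mcx^2:\ \sup_{D^{(m)}}|\mathsf v|<\rho,\ \ \sup_{D^{(m)}}|\mathsf x+\mathsf v|<L\Big\},
\]
and the events $A_0=\Omega$ and $A_{m+1}=A_m\cap\{(X_m,v_m)\in O_m\}$.
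Note that $A_m\in\mcf_{T_m}$.

\emph{Step 1: the measure $\nu_m=P(A_m\cap\{X_m\in\cdot\})$ does not depend on the solution.}
This is clear for $m=0$.
Assume it for $m$, and define $a_0$ and $f$ by \eqref{a0} and \eqref{fdef} with $X=X_m$.
Let $\tau'$ be the first $t\in[T_m,T_{m+1}]$ such that $t\ge\tau$ or $\sup_x|v_m(t,x)|\ge\rho$, with $\tau'=T_{m+1}$ if there is none.

We continue $M$ beyond $\tau'$ by an Euler scheme.
Take a grid of mesh $\eta$ in $[T_m,T_{m+1}]$ starting at $T_m$, and let $\underline t$ be the last grid point strictly before $t$.
Define $M^\eta(dz)=\Sigma^\eta(z)W(dz)$ on $D^{(m)}$, recursively over the grid intervals, by
\[
\Sigma^\eta(z)=
\begin{cases}
\sigma(z,u(z)),&T_m<t\le\tau',\\
\{a_0(z)+f(z,\underline v^\eta(z))\}^{1/2},&t>\tau',
\end{cases}
\qquad
\underline v^\eta(z)=\int_{T_m}^{\underline t}\!\int G(z,z')M^\eta(dz').
\]
The field $\Sigma^\eta$ is predictable and bounded uniformly in $\eta$.
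Let $v^\eta\in\mcx$ be defined like $v_m$, with $M^\eta$ in place of $M$.

By the local property of stochastic integrals, $v^\eta(z)=v_m(z)$ for $t\le\tau'$, and $v^\eta=v_m$ on all of $D$ on the event $\{\tau'=T_{m+1}\}$.
Hence the residual of $M^\eta$ vanishes for $T_m<t\le\tau'$.
For $t>\tau'$ it equals $f(z,\underline v^\eta(z))-f(z,v^\eta(z))$.
By \eqref{short},
\[
\sup_z\E|\Delta(z)|\le C\eta^{\gamma\beta}.
\]

Apply Proposition \ref{EPE} on the time interval $[T_m,T_{m+1}]$.
Take $h=\sum_lG(w_l,\cdot)^\top\vartheta_l$ restricted to $D^{(m)}$, with finitely many $w_l\in D$ and $\vartheta_l\in\R^d$.
For every bounded Borel function $\Phi$ on $\mcx$, we obtain
\[
\lim_{\eta\to0}\E\Big[1_{A_m}\Phi(X_m)\,e^{\ii\sum_l\vartheta_l\cdot v^\eta(w_l)}\Big]=\int\Phi\,\Psi_h\,d\nu_m .
\]
The family $(v^\eta)$ is tight in $\mcx$ by Kolmogorov's criterion.
Therefore the measures $P(A_m\cap\{(X_m,v^\eta)\in\cdot\})$ converge weakly.
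By the induction hypothesis, their limit does not depend on the solution.

Now work on $A_m$.
If $(X_m,v_m)\in O_m$, then $\tau'=T_{m+1}$ and $v^\eta=v_m$.
Otherwise, one of the two strict inequalities defining $O_m$ fails at a point with time coordinate $\tau'$.
At that point $v^\eta=v_m$, so $(X_m,v^\eta)\notin O_m$ as well.
Consequently, for every bounded continuous $F$ on $\mcx^2$ that vanishes outside $O_m$,
\[
\E[1_{A_m}F(X_m,v_m)]=\E[1_{A_m}F(X_m,v^\eta)].
\]
Letting $\eta\to0$, we see that the left-hand side does not depend on the solution.
Such functions $F$ determine the restriction of a finite measure to the open set $O_m$.
Taking the image under $(\mathsf x,\mathsf v)\mapsto\mathsf x+\mathsf v$ gives the claim for $m+1$.

\emph{Step 2: removal of the condition involving $\rho$.}
Let $z_1,z_2\in D^{(m)}$ and $p\ge2$.
By Assumption \ref{Ker} and \eqref{short},
\[
\E|v_m(z_1)-v_m(z_2)|^p\le C_p\big(|z_1-z_2|\wedge N^{-1}\big)^{p\gamma}\le C_pN^{-p\gamma/2}|z_1-z_2|^{p\gamma/2}.
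\]
Also $v_m(T_m,\cdot)=0$.
Extend $v_m|_{D^{(m)}}$ to $D$ so that it is constant in time outside $[T_m,T_{m+1}]$.
If $p\gamma/2>q+1$, Kolmogorov's inequality on $D$ gives $\E\sup_{D^{(m)}}|v_m|^p\le C_pN^{-p\gamma/2}$.
Since $A_N\subset\{\|u\|_\infty<L\}$, we conclude that
\[
P\big(\{\|u\|_\infty<L\}\setminus A_N\big)\le\sum_{m<N}P\Big(\sup_{D^{(m)}}|v_m|\ge\rho\Big)\le C_p\rho^{-p}N^{1-p\gamma/2}\longrightarrow0 .
\]
Thus the law of $u$ restricted to $\{\|u\|_\infty<L\}$ is the limit of $\nu_N$ in total variation as $N\to\infty$.
By Step 1, it does not depend on the solution.
\end{proof}

\medskip
\noindent\textbf{Proof of Theorem \ref{UL}.}
Append to $u$ the $r$ components
\[
\int_{[0,t]\times[0,x]}\big\{b(z',u(z'))\,dz'+\sigma(z',u(z'))W(dz')\big\},
\]
where $[0,x]$ is the rectangle in $\mco$ with corners $0$ and $x$.
The enlarged field solves an equation of the form \eqref{eq} that again satisfies Assumptions \ref{Ker} and \ref{Co ef}, with coefficients that ignore the new components.
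We denote it by $u$ from now on.

Fix $L$, and let $\tau$ be as above.
The field $1_{\{t\le\tau\}}\sigma^{-1}b$, evaluated along $u$, is bounded.
By Girsanov's theorem,
\[
\tilde W(dz)=W(dz)+1_{\{t\le\tau\}}\sigma^{-1}b\,dz
\]
is a white noise under an equivalent probability $\tilde P$.
Put $M(dz)=1_{\{t\le\tau\}}\sigma(z,u(z))\tilde W(dz)$ and $\tilde u=u_0+\int G\,dM$.
Then $\tilde u=u$ up to time $\tau$.
Hence $\tilde u$ has the same exit time $\tau$, and it satisfies \eqref{stopped} under $\tilde P$.
By Lemma \ref{stop}, its $\tilde P$-law restricted to $\{\|\tilde u\|_\infty<L\}$ does not depend on the solution.

It remains to return to $P$.
We have
\[
\frac{dP}{d\tilde P}=\exp\Big\{\int_D\psi\cdot dM-\frac12\int_D\psi^\top a\,\psi\,dz\Big\},\qquad\psi(z)=1_{\{t\le\tau\}}(a^{-1}b)(z,\tilde u(z)).
\]
Partition $D$ into $2^{n(q+1)}$ congruent rectangular cells.
On each cell, let $\psi_n$ be the mean of $\psi$ over the cell immediately preceding it in time, and let $\psi_n=0$ on the first layer.
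Then $\psi_n$ is predictable, and $\psi_n\to\psi$ boundedly in $L^2(D)$ for every path.
So $\int\psi_n\cdot dM\to\int\psi\cdot dM$ in $L^2(\tilde P)$.

The last $r$ components of $\tilde u$ are $M([0,t]\times[0,x])$.
Therefore $\int\psi_n\cdot dM$ is a Borel function of $\tilde u$, and this function is the same for all solutions.
It follows that the joint $\tilde P$-law of $(\tilde u,dP/d\tilde P)$, restricted to $\{\|\tilde u\|_\infty<L\}$, does not depend on the solution.
This event coincides with $\{\|u\|_\infty<L\}$, and $\tilde u=u$ on it.
Hence the $P$-law of $u$ restricted to $\{\|u\|_\infty<L\}$ is the same for all solutions.
Letting $L\to\infty$ completes the proof. $\square$

\medskip
\noindent\textbf{Proof of Corollary \ref{line}.}
The heat kernel on $\R$ satisfies Assumption \ref{Froz}(1) with $V=\sqrt T$.
Let $\ve_1=\ve_0/2$, and let $u_0$ be the heat flow of the initial function.
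For a solution $u$ and $n\ge1$, take $\Sigma(z)=\sigma(u(z))$, $v=u-u_0$, $a_0=1$ and
\[
f(z,y)=\chi(y/n)\big\{\sigma^2(u_0(z)+y)-1\big\}.
\]
Then $\|f(z,\cdot)\|_\beta\le\ve_0$, and
\[
\sup_z\E|\Delta(z)|\le\ve_1\sup_zP(|v(z)|>n)\le Cn^{-2}.
\]
By \eqref{stab} at $t=0$, the expectation $\E e^{\ii M_T(h)}$ is the limit, as $n\to\infty$, of numbers that do not depend on the solution.
Taking $h=\sum_l\vartheta_lG(w_l,\cdot)$ identifies the finite-dimensional distributions of $v$, and hence those of $u$. $\square$

\end{document}
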